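\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bE}{\mathbf E}
\newcommand{\ep}{\varepsilon}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cJ}{\mathcal J}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{main}{Main Theorem}
\numberwithin{equation}{section}

\title{The Boltzmann Diffusion Constant as an Upper Bound
for a Quantum Lorentz Gas at Fixed Density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a quantum particle in three dimensions among Poisson distributed
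point obstacles with independent random phase shifts. The density $\varrho$
is kept fixed. For every density, and in every compact interval of positive
energies, we prove that the conductivity is finite and that the mean square
displacement is $O(t)$ for all times. If time tends to infinity first and
$\varrho$ is then taken small, the diffusion constant is at most
$1+O(\varrho^c)$ times that of the linear Boltzmann equation with the full
quantum cross section.
\end{abstract}

\section{The Model and the Result}

Kinetic theory explains electrical resistance by collisions with impurities,
and it computes the conductivity from the linear Boltzmann equation. Eng and
Erd\H os \cite{EE} derived this equation from the Schr\"odinger equation with
random obstacles of density $\varrho$, for times of order $1/\varrho$ as
$\varrho\to0$. As they point out, conduction is a question about the opposite
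order of limits: the density is fixed and the time is arbitrarily long. The
particle then returns to the same obstacles without any restriction, and the
kinetic limit says nothing about the accumulated interference. In particular,
it does not exclude an infinite conductivity.

In this paper we prove the upper half of the kinetic prediction at fixed
density, with the predicted constant, for obstacles of zero range.

Let $\Lambda=(\mathbb R/L\mathbb Z)^3$. The obstacles $x_1,\dots,x_N$ form a
Poisson process of density $\varrho$ in $\Lambda$. They carry independent
real parameters $\alpha_j$ with law $\nu$. The Hamiltonian $H$ is $-\Delta$
with a point interaction \cite{AGHH} at each obstacle, that is, with the
boundary conditions
\[
 \psi(x)=\frac{q_j}{4\pi|x-x_j|}+\alpha_jq_j+o(1),\qquad x\to x_j .
\]
We call $q_j$ the \emph{charge} at $x_j$, and we denote the constant term in
such an expansion by $\psi_{\rm reg}(x_j)$. For $z=E+i\eta$, $\eta>0$, let
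$g(x-y)$ be the kernel of $G_0=(-\Delta-z)^{-1}$. Put
\[
 Bq=\sum_jq_j\,g(\cdot-x_j),\qquad
 \cG_{jj}=g_{\rm reg}(0),\qquad \cG_{ij}=g(x_i-x_j)\quad(i\ne j).
\]
The resolvent of $H$ is given by Krein's formula
\begin{equation}\label{krein}
 G=G_0+B\Theta B^{\top},\qquad \Theta=(\diag(\alpha_j)-\cG)^{-1}.
\end{equation}

At energy $E=k^2$ a single obstacle in $\mathbb R^3$ scatters isotropically.
Its $T$-matrix and its phase shift $\delta$ are
\[
 T_\alpha=\frac1{\alpha-ik/4\pi},\qquad
 e^{2i\delta}=\frac{\alpha+ik/4\pi}{\alpha-ik/4\pi},
\]
and its total cross section is $|T_\alpha|^2/4\pi=k^{-1}\Im T_\alpha$.
Throughout the paper we assume:

\medskip
\noindent\textbf{Assumption.} \emph{Under $\nu$, the variable $e^{2i\delta}$
has a strictly positive Lipschitz density on the unit circle.}
\medskip

\noindent If this holds for one $k>0$, it holds for all $k>0$. Uniformly
distributed phase shifts are an example. The scattering is not assumed to be
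weak. Set
\[
 T=\int T_\alpha\,d\nu,\qquad \Sigma=k^{-1}\Im T .
\]
The linear Boltzmann equation for this gas describes flights of speed $2k$,
interrupted by isotropic collisions with mean free path $1/(\varrho\Sigma)$.
Its diffusion constant and the free density of states are
\[
 D_B(E)=\frac{2k}{3\varrho\Sigma},\qquad n_0(E)=\frac k{4\pi^2}.
\]
The conductivity predicted by kinetic theory is $n_0D_B$.

As in \cite{EE}, the limit $L\to\infty$ is taken before all others. We
measure displacements by $d(x-y)=|f(x)-f(y)|$, where
$f:\Lambda\to\mathbb R^6$ has the components
$\frac L{2\pi}\cos\frac{2\pi x^{(i)}}L$ and
$\frac L{2\pi}\sin\frac{2\pi x^{(i)}}L$, $i=1,2,3$. Thus
$\frac2\pi|x|\le d(x)\le|x|$, where $|x|$ is the distance to the origin in
$\Lambda$, and $d(x)\to|x|$ as $L\to\infty$. Fix a compact interval
$I\subset(0,\infty)$ and a Lipschitz function $\chi\ge0$ supported in its
interior. The mean square displacement and the Kubo--Greenwood conductivity
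are
\begin{align*}
 M_L(t)&=\frac1{L^3}\,\bE\iint d(x-y)^2\,
     \big|\big(e^{-itH}\chi(H)\big)(x,y)\big|^2\,dx\,dy,\\
 \cC_L(E,\eta)&=\frac{\eta^2}{3\pi L^3}\,\bE\iint d(x-y)^2\,|G(x,y)|^2\,dx\,dy .
\end{align*}
By translation invariance, $M_L(t)$ is the expected second moment at time $t$
of the wave packet $\chi(H)\delta_0$.

\begin{main}
{\rm(i)} For every $\varrho>0$ there is a constant $C$ such that
\[
 \cC_L(E,\eta)\le C\qquad\text{for all }E\in I,\quad 0<\eta\le1,\quad L\ge100/\eta,
\]
and
\[
 \limsup_{L\to\infty}M_L(t)\le C(1+t)\qquad\text{for all }t\ge0 .
\]
{\rm(ii)} There are constants $c,C>0$, depending only on $I$ and $\nu$, such
that for every sufficiently small fixed $\varrho>0$,
\[
 \limsup_{\eta\to0}\limsup_{L\to\infty}\ \sup_{E\in I}\
 \frac{\cC_L(E,\eta)}{n_0(E)D_B(E)}\le1+C\varrho^c
\]
and
\[
 \limsup_{\eta\to0}\limsup_{L\to\infty}\,(2\eta)^2\!\int_0^\infty\! e^{-2\eta t}M_L(t)\,dt
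 \le(1+C\varrho^c)\,6\!\int\chi^2D_B\,n_0\,dE .
\]
\end{main}

The last left side equals $A$ when $M_L(t)=At$. So part (ii) bounds the true
long time diffusion constant by the Boltzmann value, and the resistivity
from below by the Drude value.

The theorem has two limitations. We do not prove the matching lower bound,
which would imply delocalization. We also do not cover the identical smooth
obstacles of \cite{EE}. The proof uses both that one obstacle is a
perturbation of rank one and that its phase shift ranges over the whole circle.

The Boltzmann equation was derived in the weak coupling limit by Spohn
\cite{Sp} and by Erd\H os and Yau \cite{EY}. Diffusion beyond the kinetic
time was proved by Erd\H os, Salmhofer and Yau \cite{ESY}; see also
\cite{He,BDH}. In these works the time is bounded in terms of the small
parameter. Results at fixed disorder have appeared recently for the lattice
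Anderson model with uniform site distribution. The preprints \cite{O3,O2}
present proofs of absolutely continuous spectrum at weak disorder in
dimensions at least three, and of pure point spectrum in dimension two.
Building on \cite{O3}, Gao \cite{Gao} proposes a proof of diffusion on
$\mathbb Z^3$ at weak disorder in an interval near the band edge. To our
knowledge, no bound of order $t$ was known for a three dimensional Lorentz
gas in the conducting regime, and the result of \cite{Gao} neither holds at
arbitrary disorder nor identifies the diffusion constant.

The proof uses no expansion in collision histories. We replace obstacles by
absorbing ones, which we call \emph{open}. The idea goes back to Lloyd's
treatment of Cauchy disorder \cite{Ll} and to B\"uttiker's voltage probes
\cite{Bu}. We use it in the form of an exact identity from \cite{O2},
reproved in Lemma \ref{L:close}, which shows that opening an obstacle with a
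Cauchy distributed parameter can only increase the expected conductivity.
The absorbing parameter is chosen as in the coherent potential approximation.

The remaining steps are new. First, we open \emph{all} obstacles at a cost
that is bounded at every density and negligible at low density (Section 3).
Second, we show that the open gas screens waves, uniformly as $\eta\to0$
(Section 4). This is the main difficulty in the continuum: the absorption is
concentrated on a sparse set of points, which has arbitrarily large holes and
clusters. We overcome it by reconstructing a wave from its values at the
obstacles. The use of matrix concentration here is in the spirit of random
sampling theory \cite{BG}. Third, we compute the conductivity of the open gas
from a flux identity and a virial identity (Section 5).

\section{Preliminaries}

\subsection{Notation}

We always assume $E=k^2\in I$, $0<\eta\le1$ and $L\ge100/\eta$, and we write
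$\kappa=\sqrt z$ with $\Im\kappa>0$. Inner products are antilinear in the
first argument, $\|\cdot\|_m$ is the Schatten norm when applied to an
operator, and $\la x\ra=(1+|x|^2)^{1/2}$. Constants $c,C$ may depend on $I$,
$\nu$, an upper bound for $\varrho$, and auxiliary exponents $\ep,m,n$. The
symbol $O_\varrho$ allows an arbitrary dependence on $\varrho$. We put
$\lambda=\max(2,1/\varrho)$, and for a random variable $Z$ and a number $r$
we write
\[
 Z\prec r\quad\text{if}\quad(\bE|Z|^m)^{1/m}\le C\lambda^\ep r
 \quad\text{for every }m\ge1,\ \ep>0 .
\]

We use the Mecke formula and the Poincar\'e inequality for a Poisson process
$\omega$ \cite{LP}:
\begin{align*}
 \bE\sum_{x\in\omega}Z(x,\omega)&=\varrho\int\bE\,Z(y,\omega\cup\{y\})\,dy,\\
 \operatorname{Var}Z&\le\varrho\int\bE\,|Z(\omega\cup\{y\})-Z(\omega)|^2\,dy .
\end{align*}

\subsection{Open obstacles}

Define $\alpha_*\in\mathbb C$ and $\gamma$ by
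\begin{equation}\label{cpa}
 \frac1{\alpha_*-ik/4\pi}=T,\qquad \gamma=-\Im\alpha_* .
\end{equation}
Then
\begin{equation}\label{optical}
 \Im T=|T|^2\Big(\gamma+\frac k{4\pi}\Big).
\end{equation}
Since $\Im T=\frac k{4\pi}\int|T_\alpha|^2d\nu>\frac k{4\pi}|T|^2$, we have
$\gamma\ge c$ on $I$. An obstacle is \emph{open} if its parameter is
$\alpha_*$, and \emph{closed} if its parameter is real. The resolvent
identity gives $\Im\cG=\eta B^*B>0$, so (\ref{krein}) makes sense for any
mixture of open and closed obstacles.

Let $O$ be the set of open obstacles. An \emph{input} is a vector
$X=(\varphi,\xi)\in L^2(\Lambda)\oplus\mathbb C^O$. Extend $\xi$ by zero to
the closed obstacles. The charges, the source and the field of $X$ are
\begin{equation}\label{field}
 q=\Theta(\sqrt\eta\,B^\top\varphi+\sqrt\gamma\,\xi),\qquad
 \sigma=\sqrt\eta\,\varphi+\sum_jq_j\delta_{x_j},\qquad\psi=G_0\sigma .
\end{equation}
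They satisfy
\begin{equation}\label{bc}
 \psi_{\rm reg}(x_j)=\alpha_jq_j-\sqrt\gamma\,\xi_j .
\end{equation}
The \emph{output} is $Y=KX:=(\sqrt\eta\,\psi,\sqrt\gamma\,q|_O)$. The
scattering matrix is $S=1+2iK$.

\begin{lemma}\label{L:unitary}
We have $\Im\la X,Y\ra=\|Y\|^2$. The operator $S$ is symmetric and unitary,
and $\|K\|_2^2\le C(L,\eta)(1+N)$.
\end{lemma}

\begin{proof}
Put $\varphi'=\sqrt\eta\,\varphi$. By (\ref{field}),
\[
 \la X,Y\ra=\la\varphi',G_0\varphi'\ra+\la\varphi',(B-\bar B)q\ra
 +\la(\diag(\alpha_j)-\cG)q,q\ra .
\]
Since $B-\bar B=2i\eta G_0^*B$, the imaginary part is
\[
 \eta\|G_0\varphi'\|^2+2\eta\Re\la G_0\varphi',Bq\ra+\eta\|Bq\|^2
 +\gamma\|q|_O\|^2=\|Y\|^2 .
\]
Hence $\|K\|\le1$ and $S^*S=1$. Symmetry is clear from (\ref{field}), so $S$
is unitary. Finally, $K-(\eta G_0\oplus0)$ has rank at most $N$.
\end{proof}

Each of the six components of $f$ defines a multiplication operator $F$ on
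$L^2(\Lambda)\oplus\mathbb C^O$; on the second summand it multiplies by the
value at $x_j$. Write $\ad=[F,\cdot\,]$ and set
\[
 \cQ=\frac12\sum_F\|\ad S\|_2^2,\qquad \cQ_4=\sum_F\|\ad^2S\|_2^2 .
\]
When every obstacle is closed, $S=1+2i\eta G$, so that
\begin{equation}\label{QC}
 \bE\cQ=6\pi L^3\cC_L(E,\eta)\qquad\text{in the original model.}
\end{equation}

\subsection{Closing one obstacle}

For $a\in O$, separate the coordinate $a$ and write
\[
 S=\begin{pmatrix}A&u\\u^\top&b\end{pmatrix},\qquad
 M_a=\sum_F\|(F-F_a)u\|^2,
\]
where $F_a$ is the value of $F$ at $x_a$. We write $u_a,b_a$ when the
obstacle has to be indicated. We have $\|u\|^2=1-|b|^2$. This number is
positive, because the $L^2$ component of $u$ does not vanish. Moreover,
$\sum_aM_a\le2\cQ$.

\begin{lemma}[{\cite[Section 3]{O2}}]\label{L:close}
If $a$ is closed with the real parameter $\alpha$, the new scattering matrix is
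\begin{equation}\label{close}
 S'=A+\Upsilon uu^\top,\qquad \Upsilon=\frac\zeta{1-b\zeta},\qquad
 \zeta=\frac{\alpha-\alpha_*}{\alpha-\bar\alpha_*}.
\end{equation}
If $\alpha$ is random and independent of $S$, then
\begin{equation}\label{closeQ}
 \bE_\alpha\,\cQ(S')\le\cQ(S)+2|\bE_\alpha\Upsilon|\,M_a .
\end{equation}
\end{lemma}

\begin{proof}
The matrix $\Theta$ changes by
\[
 -\frac{\alpha-\alpha_*}{1+(\alpha-\alpha_*)\Theta_{aa}}\,\Theta e_ae_a^\top\Theta .
\]
Since $b=1+2i\gamma\Theta_{aa}$, this gives (\ref{close}).

Consider one component $F$, and subtract a constant so that $F_a=0$. Then
$\frac12\|\ad S\|_2^2=\frac12\|\ad A\|_2^2+\|Fu\|^2$. Put
$Z=\Upsilon uu^\top$. As $S$ and $S'$ are both unitary,
\[
 A^*Z+Z^*A+Z^*Z=\bar uu^\top,\qquad AZ^*+ZA^*+ZZ^*=uu^* .
\]
Expanding $\|\ad(A+Z)\|_2^2$ and using these relations, we get
\begin{align*}
 \tfrac12\|\ad S'\|_2^2-\tfrac12\|\ad S\|_2^2
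 &=-2\Re\tr(A^*FZF)-\tr(Z^*FZF)\\
 &=-2\Re\big(\Upsilon\,u^\top FA^*Fu\big)-|\Upsilon|^2\la u,Fu\ra^2 .
\end{align*}
The last term is nonpositive, and $|u^\top FA^*Fu|\le\|Fu\|^2$.
\end{proof}

Let $\nu_*$ be the Cauchy law with center $\Re\alpha_*$ and width $\gamma$.
Under $\nu_*$, the variable $\zeta$ is uniform on the circle, so
$\int\Upsilon\,d\nu_*=0$ for every $|b|<1$. By the Assumption there is
$s_0\in(0,1)$, independent of $E\in I$, such that
\[
 \nu=s_0\nu_*+(1-s_0)\nu',
\]
where $\nu'$ is a probability measure under which $\zeta$ has a uniformly
Lipschitz density. Put
\[
 \mu(b)=\int\Upsilon\,d\nu',\qquad b_0=1+2i\gamma T .
\]
By (\ref{optical}), $|b_0|^2=1-\gamma k|T|^2/\pi\le1-c$.

\begin{lemma}\label{L:mu}
For $|b|<1$,
\[
 |\mu(b)|\le C|b-b_0|,\quad
 \int|\Upsilon|^2d\nu'\le\frac C{1-|b|^2},\quad
 \int|\Upsilon|^4d\nu'\le\frac C{(1-|b|^2)^3}.
\]
\end{lemma}

\begin{proof}
The Fourier coefficients of a Lipschitz density are summable, so
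$\mu(b)=\sum_{n\ge0}b^n\int\zeta^{n+1}d\nu'$ is bounded and analytic in the
disc. At $b=b_0$ we have $T_\alpha-T=2i\gamma T^2\Upsilon$. Thus $\Upsilon$
has mean zero under $\nu$ as well as under $\nu_*$, and $\mu(b_0)=0$. The
Schwarz lemma gives the first bound. The second follows by integrating the
Poisson kernel, and the third from $|\Upsilon|\le2/(1-|b|^2)$.
\end{proof}

\section{Comparison with the Open Gas}

Let $\bE_s$ refer to the gas in which each obstacle is independently open
with probability $s$, and otherwise closed with a parameter of law $\nu'$.
Thus $\bE_1$ refers to the \emph{open gas}, in which only the positions are
random. Define
\[
 W=\sum_{a\in O}|b_a-b_0|^2+\sum_{\substack{a,a'\in O\\a\ne a'}}|S_{aa'}|^4 .
\]
This quantity is small when the obstacles respond as if they were isolated
and each of them spreads its emission over many others. The Main Theorem
follows from three lemmas.

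\begin{lemma}\label{L:compare}
We have
\[
 6\pi L^3\cC_L\le C\,\bE_1\cQ,\qquad
 6\pi L^3\cC_L\le\bE_1\cQ+C\,(\bE_1W\cdot\bE_1\cQ_4)^{1/2}.
\]
\end{lemma}

\begin{lemma}\label{L:screen}
For every $\varrho>0$ and $\ep>0$,
\[
 L^{-3}\bE_1\cQ=O_\varrho(1),\qquad
 L^{-3}\bE_1\cQ_4\le C\varrho\lambda^{4+\ep}+O_\varrho(\eta).
\]
\end{lemma}

\begin{lemma}\label{L:main}
If $\varrho$ is small, $\eta\le\eta_0(\varrho)$ and $L\ge L_0(\varrho,\eta)$,
then for all $E\in I$
\[
 L^{-3}\bE_1W\le C\varrho^{1+c},\qquad
 L^{-3}\bE_1\cQ\le(1+C\varrho^c)\,\frac{k^3}{\pi\varrho\Im T}.
\]
\end{lemma}

The last two lemmas are proved in Sections 4 and 5.

\subsection{Proof of Lemma \ref{L:compare}}

Start from the gas with $s=s_0$, and close the open obstacles one at a time
with independent parameters of law $\nu_*$. The result is the original model.
By (\ref{QC}) and (\ref{closeQ}),
\begin{equation}\label{free}
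 6\pi L^3\cC_L\le\bE_{s_0}\cQ .
\end{equation}

Let $Z$ be one of $\cQ,\cQ_4,W$. Let $\Delta_aZ$ be the mean change of $Z$
when $a$ is closed with a parameter of law $\nu'$. Given the positions,
$\bE_sZ$ is a polynomial in $s$, and differentiation gives
\begin{equation}\label{russo}
 -\frac d{ds}\bE_sZ=\frac1s\,\bE_s\sum_{a\in O}\Delta_aZ .
\end{equation}
Lemma \ref{L:unitary} justifies the average over the positions. We claim that
in all three cases
\begin{equation}\label{gron}
 \sum_{a\in O}\Delta_aZ\le CZ .
\end{equation}
For $Z=\cQ$ this follows from (\ref{closeQ}).

For the other two cases, let $U$ be the operator on $\mathbb C^O$ whose
columns are the vectors $u_a$, extended by zero at $a$. Let
$\mu=\diag(\mu(b_a))$. Then $\|U\|\le2$ and
$\sum_a\mu(b_a)u_au_a^\top=U\mu U^\top$. Also, $\ad U$ consists of the
corresponding columns of $\ad S$.

\medskip
\noindent\emph{The case $Z=\cQ_4$.} Fix a component $F$. We drop the terms
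that disappear together with the coordinate $a$. By (\ref{close}) and Lemma
\ref{L:mu}, the sum of the remaining changes is at most
\[
 2\|\ad^2S\|_2\,\|\ad^2(U\mu U^\top)\|_2
 +C\sum_a\frac{\|\ad^2(u_au_a^\top)\|_2^2}{\|u_a\|^2}.
\]
The last sum is at most $C\sum_a\|(F-F_a)^2u_a\|^2\le C\|\ad^2S\|_2^2$. By
the Leibniz rule,
\[
 \|\ad^2(U\mu U^\top)\|_2\le C\|\ad^2S\|_2+C\|\ad S\|_4^2 .
\]
With $D=\ad S$, cyclicity of the trace and H\"older's inequality give
\[
 \|D\|_4^4=-\tr\big(S\ad(D^*DD^*)\big)\le3\|\ad^2S\|_2\|D\|_4^2 .
\]
This proves (\ref{gron}) for $\cQ_4$.

\medskip
\noindent\emph{The case $Z=W$.} Here all indices run over $O$. Put
$\phi_a=\sum_{i\ne a}|S_{ia}|^4\le\|u_a\|^4$. If $\|u_a\|$ is small, then
$|b_a-b_0|\ge c$. Hence
\begin{equation}\label{phia}
 \sum_a\frac{\phi_a}{\|u_a\|^2}\le C\sum_a\big(\phi_a+|b_a-b_0|^2\big)=CW .
\end{equation}
The matrix $(|S_{ij}|^2)$ is symmetric with row sums at most one, so it is a
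contraction on $\ell^2(O)$. The diagonal part of $W$ therefore contributes to
(\ref{gron}) at most
\[
 C\sum_{a,i}|b_a-b_0|\,|S_{ai}|^2\,|b_i-b_0|+C\sum_a\frac{\phi_a}{\|u_a\|^2}\le CW .
\]
For the off-diagonal part we use
\[
 |x+y|^4\le|x|^4+4\Re(|x|^2\bar xy)+C|x|^2|y|^2+C|y|^4 .
\]
The terms linear in $\Upsilon$ sum to at most
\[
 4\Big(\sum_{i\ne j}|S_{ij}|^6\Big)^{1/2}\|U\mu U^\top\|_2\le CW^{1/2}\|\mu\|_2\le CW .
\]
For a given $a$, the other terms are at most
\[
 \frac C{\|u_a\|^2}\sum_{i,j\ne a}|S_{ia}|^2|S_{ij}|^2|S_{ja}|^2
 +\frac{C\phi_a^2}{\|u_a\|^6}\le\frac{C\phi_a}{\|u_a\|^2}.
\]
Now (\ref{phia}) completes the proof of (\ref{gron}).

\medskip
By (\ref{russo}), (\ref{gron}) and Gronwall's inequality,
$\bE_sZ\le C\bE_1Z$ for $s_0\le s\le1$. With (\ref{free}), this gives the
first assertion. For the second, note that $\sum_aM_a^2\le C\cQ_4$. Hence
\[
 -\frac d{ds}\bE_s\cQ\le C\,\bE_s\sum_a|b_a-b_0|M_a
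 \le C(\bE_sW\cdot\bE_s\cQ_4)^{1/2}\le C(\bE_1W\cdot\bE_1\cQ_4)^{1/2}.
\]
Integrate from $s_0$ to $1$ and use (\ref{free}). \qed

\subsection{Proof of the Main Theorem}

The bound on $\cC_L$ in (i) follows from Lemmas \ref{L:compare} and
\ref{L:screen}. Under the conditions of Lemma \ref{L:main}, the error term in
Lemma \ref{L:compare} is at most $CL^3\varrho^{-1+c/2-\ep}$. Since
$k^3/(\pi\varrho\Im T)=6\pi n_0D_B$, we obtain the bound on $\cC_L$ in (ii).

It remains to pass to the time evolution. Let $E_i,\psi_i$ be the eigenvalues
and orthonormal eigenfunctions of $H$. Write
\[
 w_{ij}=\sum_F|\la\psi_i,F\psi_j\ra|^2,\quad\Delta_{ij}=E_i-E_j,\quad
 \chi_i=\chi(E_i),\quad G_i=(E_i-z)^{-1}.
\]
Then
\begin{align}
 3\pi\eta^{-2}\cC_L(E,\eta)&=L^{-3}\,\bE\sum w_{ij}|G_i-G_j|^2,\label{sp1}\\
 M_L(t)&=L^{-3}\,\bE\sum w_{ij}\big[(\chi_i-\chi_j)^2
   +2\chi_i\chi_j(1-\cos\Delta_{ij}t)\big].\label{sp2}
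\end{align}
Only pairs with at least one eigenvalue in $I$ contribute to (\ref{sp2}). For
such pairs, $\min(1,\Delta_{ij}^2)\le C|G_i-G_j|^2$ at $\eta=1$ and any
$E\in I$. By (\ref{sp1}), the following are therefore bounded uniformly in
$L\ge100$:
\begin{itemize}
\item $M_L(t)$ on bounded time intervals;
\item the contribution of $(\chi_i-\chi_j)^2$, for all $t$;
\item the contribution of $|\Delta_{ij}|>\delta$, for all $t$ and any fixed $\delta>0$.
\end{itemize}

Next,
\[
 2\eta\int_0^\infty e^{-2\eta t}\,2(1-\cos\Delta_{ij}t)\,dt
 =\frac{2\Delta_{ij}^2}{\Delta_{ij}^2+4\eta^2}
 =\frac\eta\pi\int_{\mathbb R}|G_i-G_j|^2\,dE .
\]
If $|\Delta_{ij}|\le\delta$, the region $|E-E_i|>2\delta$ carries a fraction
$o(1)$ of the last integral as $\eta\to0$, uniformly in $i,j$. Let
$\chi_\delta(E)=\sup_{|E'-E|\le3\delta}\chi(E')$, with $\delta$ so small that
$\chi_\delta$ is supported in $I$. We conclude that
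\[
 2\eta\int_0^\infty e^{-2\eta t}M_L(t)\,dt
 \le\frac{3+o(1)}\eta\int\chi_\delta^2\,\cC_L(E,\eta)\,dE+O_{\varrho,\delta}(1).
\]
Multiply by $2\eta$ and let $L\to\infty$, $\eta\to0$, $\delta\to0$, in this
order. This proves (ii). Finally,
$1-\cos\Delta t\le C\Delta^2/(\Delta^2+4t^{-2})$. So $M_L(t)$ is at most a
constant times the last left side with $\eta=1/t$, which proves (i). \qed

\section{Estimates on the Propagator}

From now on all obstacles are open, and $\bE=\bE_1$. Every statement in
Sections 4.1--4.3 holds for the Poisson configuration, and also for that
configuration with an additional obstacle at the origin. We write
$\|X\|_D$ for the norm of the part of an input, output or field located in
$D\subset\Lambda$. Balls are denoted by $B(x,R)$.

\subsection{A local representation of the field}

Fix a smooth function $\theta$ that equals one on $[0,\frac12]$ and zero on
$[1,\infty)$, and let $\theta_R(r)=\theta(r/R)$. For $1\le R\le1/\eta$ and
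$r=|x|$, put
\[
 h_R(x)=\theta_R(r)\frac{e^{i\kappa r}}{4\pi r},\qquad
 \Pi_R(x)=\big(\theta_R''+2i\kappa\theta_R'\big)(r)\,\frac{e^{i\kappa r}}{4\pi r}.
\]
Both are supported in $B(0,R)$, and $(-\Delta-z)h_R=\delta_0-\Pi_R$. Hence
every field satisfies
\begin{equation}\label{rep}
 \psi=\Pi_R*\psi+h_R*\sigma .
\end{equation}

The Fourier transform in $\mathbb R^3$ of $\Pi_R$ is
\[
 \int_0^\infty(\theta_R''+2i\kappa\theta_R')(r)\,e^{i\kappa r}\,
 \frac{\sin|p|r}{|p|}\,dr .
\]
Since $|\kappa-k|\le C/R$, integration by parts gives, for every $n$,
\begin{equation}\label{pihat}
 |\widehat\Pi_R(p)|\le C\la R(|p|-k)\ra^{-n}.
\end{equation}
The same estimate holds for $\partial_Rh_R$, which has the same form. Define
$a_R\in L^2(\mathbb R^3)$ by
\[
 \widehat a_R(p)^2=R\,\la R(|p|-k)\ra^{-1}\la p\ra^{-4},\qquad\widehat a_R>0 .
\]
Then
\begin{equation}\label{symbols}
\begin{gathered}
 |\widehat h_R-\widehat h_1|\le C\widehat a_R^{\,2},\qquad
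 |\widehat\Pi_R|\le CR^{-1/2}\widehat a_R,\qquad \widehat a_R\le R^{1/2},\\
 \|a_R\|^2\le C\log2R,\qquad\|\Pi_R\|^2\le C/R .
\end{gathered}
\end{equation}

\subsection{Reconstruction from the obstacles}

Call a Poisson point \emph{isolated} if there is no other obstacle within
distance one. In the absence of the additional obstacle, the isolated points
form a stationary process of density $\varrho'=\varrho e^{-4\pi\varrho/3}$.
We identify balls of radius at most $10/\eta$ with subsets of $\mathbb R^3$,
and we write $v_y=v(\cdot-y)$.

\begin{lemma}\label{L:conc}
Let $v,v'\in L^2(\mathbb R^3)$ have norms at most $\beta$ and Fourier
transforms bounded by $\beta_\infty$, where $\beta\le C\beta_\infty$. Let $D$
be a ball of radius at most $3R$. Let $J$ be the set of all obstacles in $D$,
or the set of isolated points in $D$, and let $\varrho_J$ be $\varrho$ or
$\varrho'$, respectively. Then for $m\ge2$,
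\[
 \Big(\bE\Big\|\sum_{y\in J}|v_y\ra\la v'_y|
 -\varrho_J\int_D|v_y\ra\la v'_y|\,dy\Big\|^m\Big)^{1/m}
 \le CR^{3/m}\big(\beta^2+\varrho^{1/2}\beta\beta_\infty\big).
\]
\end{lemma}

\begin{proof}
The additional obstacle changes a bounded number of terms, each of norm at
most $\beta^2$, so we may omit it. Divide $D$ into $O(R^3)$ pieces by unit
cubes $Q$, and let $Z_Q$ be the centered contribution of $Q$. The cubes split
into a bounded number of families, within each of which the $Z_Q$ are
independent. To each family we apply the noncommutative Rosenthal inequality
\cite{JX}. It states that for independent centered $Z_Q$, the quantity
$(\bE\|\sum Z_Q\|_m^m)^{1/m}$ is at most $C_m$ times
\[
 \Big(\sum\bE\|Z_Q\|_m^m\Big)^{1/m}
 +\Big\|\Big(\sum\bE Z_Q^*Z_Q\Big)^{1/2}\Big\|_m
 +\Big\|\Big(\sum\bE Z_QZ_Q^*\Big)^{1/2}\Big\|_m .
\]
The first term is at most $CR^{3/m}\beta^2$. If $N_Q$ is the number of
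obstacles in $Q$, then
\[
 \sum_Q\bE Z_Q^*Z_Q\le\beta^2\sum_Q\bE\Big[N_Q\sum_{x_j\in Q\cap D}
 |v'_{x_j}\ra\la v'_{x_j}|\Big]\le C\varrho\beta^2\int_D|v'_y\ra\la v'_y|\,dy .
\]
The right side has norm at most $C\varrho\beta^2\beta_\infty^2$ and trace at
most $C\varrho R^3\beta^4$. This bounds the second term by
$CR^{3/m}\varrho^{1/2}\beta\beta_\infty$. The third is treated in the same way.
\end{proof}

Let $Pq=\sum q_j\delta_{x_j}$, where the sum is over the obstacles in such a
ball $D$. The lemma with $v=v'=a_R$ shows that the operator
$q\mapsto a_R*Pq$ satisfies
\begin{equation}\label{aP}
 \big(\bE\|a_R*P\|^{2m}\big)^{1/m}\le CR^{3/m}(1+\varrho R)\log2R .
\end{equation}

\begin{proposition}\label{P:obs}
Let $0<\ep\le\frac12$, $n\ge1$ and $\Gamma(R)=R^{1+3\ep}(1+\varrho R)^3$. Let
$x\in\Lambda$ and $R\ge\lambda^{1+\ep}$. With probability at least
$1-CR^{-n}$, every input satisfies
\begin{equation}\label{obs}
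 \|\psi\|^2_{B(x,R)}\le C\Gamma(R)\big(\|X\|^2_{B(x,CR)}+\|Y\|^2_{B(x,CR)}\big)
 +R^{-n}\|X\|^2 .
\end{equation}
The component of $X$ at the additional obstacle may be omitted from the first
term. If $R>1/\eta$, then {\rm(\ref{obs})} holds surely.
\end{proposition}

\begin{proof}
For $R>1/\eta$ we have $\|\psi\|_D^2\le\eta^{-1}\|Y\|_D^2\le R\|Y\|_D^2$ for
every $D$. So let $R\le1/\eta$. We may also assume that $R$ exceeds any given
constant. Write $B_r=B(x,r)$, $\Pi=\Pi_R$, $h=h_R$ and
$\cN=R^\ep(1+\varrho R)$. Let $P$ refer to $B_{3R}$, and let $J$ be the set of
isolated points in $B_{2R}$. Define
\[
 \mathcal E\psi=\frac1{\varrho'}\sum_{y\in J}\Pi_y\,(\Pi*\psi)(y)
 -\int_{B_{2R}}\Pi_y\,(\Pi*\psi)(y)\,dy .
\]
Call $R$ \emph{good} if each unit ball contains at most $R^\ep$ of the
obstacles in $B_{3R}$, and if
\[
 \|a_R*P\|^2\le\cN,\qquad\|\mathcal E\|\le R^{-\ep/4}.
\]
Lemma \ref{L:conc} and (\ref{symbols}) bound the $m$-th moment norm of
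$\|\mathcal E\|$ by
\[
 CR^{3/m}(\varrho R)^{-1/2}\le CR^{3/m-\ep/3}.
\]
Together with (\ref{aP}) and the Poisson tail, this shows that $R$ is good
with probability at least $1-CR^{-n}$, for every $n$.

Suppose that $R$ is good. Put $e=\|X\|_{B_{3R}}+\|Y\|_{B_{3R}}$, omitting the
input at the additional obstacle, and restrict $\sigma$ to $B_{3R}$. By
(\ref{symbols}), the operators below have the norms
\begin{equation}\label{norms}
 \|h*P\|\le C(R\cN)^{1/2},\quad
 \|\Pi*P\|\le C(\cN/R)^{1/2},\quad
 \|P^*(h-h_1)*P\|\le C\cN .
\end{equation}
Here $P^*$ is evaluation at the obstacles, and we used the bound on their
local number to estimate $h_1*P$. Since $|\widehat h|\le CR$ and
$\eta R\le1$, it follows that
\[
 \|h*\sigma\|\le C(R\cN)^{1/2}e .
\]

At a point $x_j\in J$, (\ref{rep}) and (\ref{bc}) give
\[
 (\Pi*\psi)(x_j)=\Big(\alpha_*-\frac{i\kappa}{4\pi}\Big)q_j-\sqrt\gamma\,\xi_j
 -\big((h-h_1)*Pq\big)(x_j)-\sqrt\eta\,(h*\varphi)(x_j).
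\]
Isolation is used here: no other charge contributes through $h_1$. By
(\ref{norms}), the norm of this sequence in $\ell^2(J)$ is at most $C\cN e$.
Applying (\ref{rep}) twice, we have on $B_R$
\[
 \psi=\frac1{\varrho'}\sum_{y\in J}\Pi_y\,(\Pi*\psi)(y)-\mathcal E\psi
 +h*\sigma+\Pi*h*\sigma .
\]
The term $\mathcal E\psi$ depends only on the restriction of $\psi$ to
$B_{3R}$. Using (\ref{norms}) and $\varrho'R\ge c$, we arrive at
\begin{equation}\label{step}
 \|\psi\|_{B_R}\le C\,\Gamma(R)^{1/2}e+R^{-\ep/4}\|\psi\|_{B_{3R}} .
\end{equation}

With probability at least $1-CR^{-n}$, all radii $3^iR\le1/\eta$, $i\ge0$, are
good. Iterate (\ref{step}) over these radii, and use the first sentence of
the proof at the next one. Since $\Gamma(3R)\le3^6\Gamma(R)$ and $R$ is large,
\[
 \|\psi\|_{B_R}\le C\,\Gamma(R)^{1/2}\sum_{i\ge0}R^{-i\ep/5}
 \big(\|X\|_{B_{3^{i+1}R}}+\|Y\|_{B_{3^{i+1}R}}\big).
\]
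As $\|Y\|\le\|X\|$, the terms with $i$ larger than a constant depending on
$n$ and $\ep$ sum to at most $R^{-n}\|X\|$. This proves (\ref{obs}).
\end{proof}

\subsection{Decay of the field}

\begin{proposition}\label{P:decay}
We have
\begin{equation}\label{ap1}
 \sup_{\|X\|\le1}\|\psi\|_{B(0,2\lambda)}\prec\lambda^{1/2}.
\end{equation}
For every $n$, with the supremum now restricted to inputs of norm at most one
that are supported in $B(0,1)$,
\begin{equation}\label{ap2}
 \sup\|\la x/\lambda\ra^nY\|\prec1,\qquad
 \sup\|\la x/\lambda\ra^n\psi\|\prec\lambda^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}
Given $r\ge\lambda^{1+\ep}$, apply (\ref{obs}) at $x=0$ with the first of the
radii $r,2r,4r,\dots$ for which it holds. The tail of this radius decays
faster than any power. Hence
\begin{equation}\label{crude}
 \bE\sup_{\|X\|\le1}\|\psi\|_{B(0,r)}^{2m}\le C\,\Gamma(r)^m .
\end{equation}
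Since $\ep$ is arbitrary, this implies (\ref{ap1}).

Now let $\|X\|\le1$ with $X$ supported in $B(0,1)$. The current
$\mathbf j=\Im(\bar\psi\nabla\psi)$ is $O(|x-x_j|^{-2})$ near each obstacle
outside $B(0,1)$. By (\ref{bc}), it satisfies there
\[
 \operatorname{div}\mathbf j=-\eta|\psi|^2-\gamma\sum|q_j|^2\delta_{x_j}.
\]
Thus, for every Lipschitz function $\vartheta$ that vanishes near $B(0,1)$,
\begin{equation}\label{flux}
 \la Y,\vartheta Y\ra=\int\nabla\vartheta\cdot\mathbf j .
\end{equation}

Take $\ep\le\frac1{20}$, a large $r\ge\lambda^{1/(1-11\ep)}$, and
$R=\lambda r^\ep$. Then $r^\ep\le R\le r^{1-10\ep}$ and
$\Gamma(R)\le Cr^{1-4\ep}$. Cover $B(0,5r)$ by balls of radius $R$ with
bounded overlap. Outside an event whose probability decays faster than any
power of $r$, the following hold:
\begin{itemize}
\item (\ref{obs}) is valid for all balls of the cover, with $n$ as large as we wish;
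\item each unit ball in $B(0,5r)$ contains at most $r^\ep$ obstacles;
\item no two obstacles in $B(0,5r)$ are closer than $\exp(-r^\ep)$.
\end{itemize}

We estimate $\mathbf j$ by (\ref{rep}) with radius one. The smooth part
$\Pi_1*\psi$ is locally bounded in $C^1$ by the local $L^2$ norm of $\psi$.
The functions $h_1$, $\nabla h_1$ and $\Im(\bar h_1\nabla h_1)$ are
integrable, and
\[
 \int|h_1(x-x_i)|\,|\nabla h_1(x-x_j)|\,dx\le C+C\big|\log|x_i-x_j|\big|
 \qquad(i\ne j).
\]
Consequently, for $r/2\le|y|\le r$,
\begin{equation}\label{jloc}
 \int_{B(y,1)}|\mathbf j|\le C\|\psi\|^2_{B(y,2)}+Cr^{2\ep}\|Y\|^2_{B(y,2)} .
\end{equation}

Let $e(r')$ be the squared norm of $Y$ outside $B(0,r')$. Divide $[r/2,r]$
into $m$ equal intervals $[r_i,r_{i+1}]$. Apply (\ref{flux}) with a radial
$\vartheta$ that rises linearly from zero to one in the middle third of such
an interval. By (\ref{jloc}) and (\ref{obs}),
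\[
 e(r_{i+1})\le Cr^{-4\ep}e(r_i)+r^{-n}
\]
for any prescribed $n$. We have $e(r/2)\le1$, and $m$ is arbitrary. Thus
$e(r)\le Cr^{-n}$ for any prescribed $n$. One more application of (\ref{obs})
gives the same bound for $\|\psi\|^2$ on $\{2r\le|x|\le4r\}$.

On the exceptional event we use $\|Y\|\le1$, (\ref{crude}) and H\"older's
inequality. Summing over dyadic $r$, we see that the region
$|x|\ge C\lambda^{1/(1-11\ep)}$ contributes $O(1)$ to all moments in
(\ref{ap2}). In the remaining ball the weight is at most $\lambda^{Cn\ep}$,
and we use $\|Y\|\le1$ and (\ref{crude}) again.
\end{proof}

\subsection{Proof of Lemma \ref{L:screen}}

The quantities $\cQ$ and $\cQ_4$ are comparable to the sum of the squared
entries of $K$, weighted by $d^{2n}$ with $n=1$ and $n=2$. Add an obstacle at
the origin, and put
\begin{equation}\label{palm}
 q=\Theta e_0,\qquad\psi=Bq .
\end{equation}
These are the charges and the field of the input $e_0/\sqrt\gamma$. By the
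Mecke formula and (\ref{ap2}), the entries between two obstacles contribute
\[
 \varrho\gamma^2\,\bE\sum_jd(x_j)^{2n}|q_j|^2\le C\varrho\lambda^{2n+\ep}
\]
per unit volume. The entries between an obstacle and $L^2(\Lambda)$
contribute $2\varrho\gamma\eta\,\bE\|d^n\psi\|^2=O_\varrho(\eta)$.

The remaining block contributes $\eta^2\bE\|d^nG(\cdot,0)\|^2$, computed
without the additional obstacle. Since $g-h_1=G_0\Pi_1$, the function
$\sqrt\eta\,(G(\cdot,0)-h_1)$ is the field of the input
\[
 \varphi=\Pi_1,\qquad\xi_j=\sqrt{\eta/\gamma}\;h_1(x_j).
\]
This input is supported in $B(0,1)$. Its squared norm has a bounded moment of
order $4/3$, because $|x|^{-8/3}$ is locally integrable. By (\ref{ap2}) and
H\"older's inequality, this block also contributes $O_\varrho(\eta)$.

This proves the lemma. We record the more precise conclusion
\begin{equation}\label{Qpalm}
 L^{-3}\bE\cQ=2\varrho\gamma^2\,\bE\sum_jd(x_j)^2|q_j|^2+O_\varrho(\eta).
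\end{equation}
\qed

\section{Computation of the Main Term}

In this section we prove Lemma \ref{L:main}. Thus $\varrho$ is small and
$\lambda=1/\varrho$. We take $\eta$ small in terms of $\varrho$, and then $L$
large. Errors that vanish in this order of limits will be absorbed into the
displayed ones. The exponent $c>0$ may decrease from line to line, and $\ep$
is always chosen small compared with it.

Let $\omega$ be the Poisson configuration. Let $q,\psi$ be defined by
(\ref{palm}) for $\omega\cup\{0\}$, and put $\sigma=\sum q_j\delta_{x_j}$ and
$\tau=q_0$. In any configuration, let $\psi_j=B\Theta e_j$ be the field
emitted by the obstacle $j$. Since $\|\Theta\|\le1/\gamma$, all charges of
such fields are bounded. Lemma \ref{L:unitary} gives
\begin{equation}\label{ward}
 \Im\tau=\gamma\|q\|^2+\eta\|\psi\|^2 .
\end{equation}

Suppose we add one more obstacle at $y$. Let $\psi_y$ be the field that it
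emits in $\omega\cup\{0,y\}$, and let $\tau_y=\Theta_{yy}$. The old charges
solve the new linear system up to the error $-\psi(y)e_y$. Hence the new
charges and the new field are
\begin{equation}\label{add}
 q^+=q+\psi(y)\,\Theta e_y,\qquad q^+_y=\tau_y\psi(y),\qquad
 \psi^+=\psi+\psi(y)\psi_y .
\end{equation}

\subsection{Preliminary estimates}

A \emph{test function} is a bounded function $\phi$ supported in $B(0,2)$;
constants may depend on its supremum. Apply (\ref{rep}) with $R=\lambda$ to
the field $\Psi=\sum\xi_j\psi_j$, where $\|\xi\|\le1$. This gives
\[
 |\la\phi,\Psi\ra|\le C\lambda^{-1/2}\|\Psi\|_{B(0,2\lambda)}
 +C\Big(\sum_{|x_j|\le2\lambda}\la x_j\ra^{-2}\Big)^{1/2}.
\]
The last sum has bounded moments of all orders. By (\ref{ap1}) and duality,
\begin{equation}\label{test}
 \sum_j|\la\phi,\psi_j\ra|^2\prec1 .
\end{equation}
In the configuration $\omega$, the same argument applies to the value
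$\Psi(0)$, with $|x_j|^{-2}$ in place of $\la x_j\ra^{-2}$. It shows that
\begin{equation}\label{Imom}
 \mathcal I:=\sum_j|\psi_j(0)|^2\qquad\text{satisfies}\qquad
 \bE\,\mathcal I^{4/3}\le C\lambda^\ep .
\end{equation}

Let $D$ be a function of $\omega\cup\{0\}$. Let $D_y$ be the same function of
$\omega\cup\{0,y\}$, translated so that $y$ becomes the origin. Translation
invariance, the Mecke formula and (\ref{Imom}) yield
\begin{equation}\label{transport}
 \varrho\int\bE\,|\psi(y)|^2|D_y|^2\,dy=\bE\big[\mathcal I\,|D|^2\big]
 \le C\lambda^\ep(\bE|D|^8)^{1/4}.
\end{equation}

Next let $1\le R\le\lambda$, and split $\sigma$ by cubes of side $R$. On each
cube, the norm of the map from the charges to $h_R*\sigma$ is
$\prec R^{1/2}$, by (\ref{symbols}) and (\ref{aP}). The same bound holds for
the supremum of these norms weighted by $\la x/\lambda\ra^{-1}$, as one sees
by summing high moments. The images of different cubes have bounded overlap.
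So (\ref{ap2}) gives, for every $n$,
\begin{equation}\label{near}
 \|\la x/\lambda\ra^nh_R*\sigma\|\prec R^{1/2}.
\end{equation}
In the same way, $\|\Pi_1*\sigma\|\prec1$.

\begin{lemma}\label{L:spread}
We have $\displaystyle\varrho\,\bE\int\min(1,|\psi|^4)\le C\varrho^{1/5-\ep}$.
\end{lemma}

\begin{proof}
By (\ref{pihat}) and the Fourier formula for radial functions, the kernel of
$\Pi_R\Pi_R^*$ is bounded by $C/(R|x|)$. The Hardy--Littlewood--Sobolev
inequality then shows that convolution with $\Pi_R$ maps $L^2$ to $L^6$ with
norm at most $CR^{-1/2}$. It is also bounded on $L^2$, so
$\int|\Pi_R*\psi|^4\le CR^{-3/2}\|\psi\|^4$. By (\ref{rep}), (\ref{ap2}) and
(\ref{near}),
\[
 \int\min(1,|\psi|^4)\le C\int|\Pi_R*\psi|^4+C\|h_R*\sigma\|^2
 \prec R^{-3/2}\lambda^2+R .
\]
Choose $R=\lambda^{4/5}$.
\end{proof}

\subsection{The field near an obstacle}

The next lemma says that almost none of the emitted wave comes back.

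\begin{lemma}\label{L:local}
There is $c>0$ such that for every $m\ge2$ and every test function $\phi$,
\[
 \bE|\tau-T|^m+\bE|\la\phi,\psi-Tg\ra|^m\le C\varrho^c .
\]
\end{lemma}

\begin{proof}
\emph{Fluctuations.} Let $Z$ be $\tau$ or $\la\phi,\psi\ra$. Correspondingly,
let $Z_j$ be $\Theta_{0j}$ or $\la\phi,\psi_j\ra$. Then
$\sum_j|Z_j|^2\prec1$, by (\ref{test}). By (\ref{add}), adding an obstacle at
$y$ changes $Z$ by $\psi(y)Z_y$.

Let $\widetilde Z$ be the nearest point to $Z$ in the disc of radius
$\lambda^\ep$. Apply the Poincar\'e inequality to $\widetilde Z$, and split
the integral according to whether $|\psi(y)|\le\delta:=\varrho^{1/40}$. The
Mecke formula and Lemma \ref{L:spread} give
\[
 \operatorname{Var}\widetilde Z\le\delta^2\,\bE\sum_j|Z_j|^2
 +4\lambda^{2\ep}\delta^{-4}\varrho\,\bE\int\min(1,|\psi|^4)\le C\varrho^c .
\]
Since $Z\prec1$, the truncation error is smaller than any power of $\varrho$.
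The Schwarz inequality and $Z\prec1$ then extend the bound to all moments:
\begin{equation}\label{fluct}
 \bE|Z-\bE Z|^m\le C\varrho^c .
\end{equation}

\emph{The mean.} Put $\tau_*=\bE\tau$. We first need a rough lower bound on
$\Im\tau_*$. By (\ref{bc}) and (\ref{rep}),
\begin{equation}\label{bc0}
 1=\alpha_*\tau-\psi_{\rm reg}(0)
 =\Big(\alpha_*-\frac{i\kappa}{4\pi}\Big)\tau-(\Pi_\lambda*\psi)(0)
 -\sum_{j\ne0}h_\lambda(x_j)q_j .
\end{equation}
Use (\ref{obs}) with $R=\lambda^{1+\ep}$, omitting the input at the origin,
and use $\bE\sum_{j\ne0}|h_\lambda(x_j)|^2\le C$. With probability at least
$\frac12$, the right side of (\ref{bc0}) is at most
$C\lambda^{C\ep}\|Y\|+C\lambda^{-1}$ in absolute value. By (\ref{ward}),
$\Im\tau=\|Y\|^2$. Renaming $\ep$, we get $\Im\tau_*\ge c\lambda^{-\ep}$.

By (\ref{add}) and the Mecke formula,
$\bE\sigma=\tau_*\delta_0+\varrho\,\bE[\tau_y\psi(y)]\,dy$. Therefore
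\[
 (-\Delta-z-\varrho\tau_*)\,\bE\psi=\tau_*\delta_0+\varrho\,r,\qquad
 r(y)=\bE\big[(\tau_y-\tau_*)\psi(y)\big].
\]
From (\ref{transport}) and (\ref{fluct}), $\|r\|^2\le C\varrho^{c-1}$. Let
$g_*$ be the free Green function at $z+\varrho\tau_*$. Then
$\|g_*\|^2\le C\lambda^{1+\ep}$, and $g_*-g=O(\varrho)$ on bounded sets. Thus
\[
 \bE\psi=\tau_*g_*+\varrho\,g_**r,\qquad
 \sup|\varrho\,g_**r|\le\varrho\|g_*\|\,\|r\|\le C\varrho^c .
\]
The regular part of $\bE\psi$ at the origin is $\bE\psi_{\rm reg}(0)$.
Indeed, by the Mecke formula both equal
$\tau_*g_{\rm reg}(0)+\varrho\int g(y)\,\bE[\tau_y\psi(y)]\,dy$. Taking the
expectation in (\ref{bc0}), we find
\[
 1=\Big(\alpha_*-\frac{ik}{4\pi}\Big)\tau_*+O(\varrho^c).
\]
By (\ref{cpa}), $\tau_*=T+O(\varrho^c)$. It follows that
$\bE\la\phi,\psi\ra=T\la\phi,g\ra+O(\varrho^c)$. Together with (\ref{fluct}),
this proves the lemma.
\end{proof}

The first assertion of Lemma \ref{L:main} follows. Indeed,
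$|q_y^+|\le C\min(1,|\psi(y)|)$ by (\ref{add}), so
\[
 L^{-3}\bE W=4\gamma^2\varrho\,\bE|\tau-T|^2
 +16\gamma^4\varrho^2\int\bE|q_y^+|^4\,dy\le C\varrho^{1+c}.
\]

\subsection{Flux and momentum balance}

Put $N_n=\bE\int|x|^n|\psi|^2$. By (\ref{ap2}),
$N_n\le C\lambda^{n+1+\ep}$. The Schwarz inequality, (\ref{transport}) and
Lemma \ref{L:local} allow us to replace $\tau_y$ by $T$ in the Mecke formula:
\begin{equation}\label{charges}
 \bE\sum_{j\ne0}|x_j|^n|q_j|^2=\varrho|T|^2N_n+O(\lambda^{n-c}),\qquad n=0,2 .
\end{equation}
Inserting the case $n=0$ into (\ref{ward}), and using (\ref{optical}), we get
\begin{equation}\label{N0}
 \gamma\varrho N_0=\frac k{4\pi}+O(\varrho^c).
\end{equation}

To find $N_2$, we work with the smoothed field $v=\Pi*\psi$, where
$\Pi=\Pi_1$. It satisfies
\begin{equation}\label{veq}
 (-\Delta-z)v=\Pi*\sigma .
\end{equation}
By (\ref{near}) with $R=1$,
\begin{equation}\label{vpsi}
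 \bE\int|x|^n|v|^2=N_n+O(\lambda^{n+1-c}),\qquad n=0,2 .
\end{equation}
We shall test (\ref{veq}) with $\cA v$, where $\cA$ is one of
\[
 \cA_2=|x|^2,\qquad\cA_1=x\cdot\nabla+\tfrac32 .
\]
On the torus, the coordinate $x$ is cut off smoothly outside $|x|\le L/4$. By
(\ref{ap2}) and (\ref{transport}), the resulting errors vanish as
$L\to\infty$, so we calculate as in $\mathbb R^3$. Define
\[
 \cJ=\bE\int x\cdot\Im(\bar v\nabla v).
\]
Then $\bE\la\cA_1v,v\ra=-i\cJ$. Integration by parts in (\ref{veq}) gives
\begin{align}
 \Im\bE\la\cA_2v,\Pi*\sigma\ra&=2\cJ+O_\varrho(\eta),\label{id2}\\
 \Re\bE\la\cA_1v,\Pi*\sigma\ra&=\bE\|\nabla v\|^2+O_\varrho(\eta)
 =k^2N_0+O(\lambda^{1-c}).\label{id1}
\end{align}
In the last step we used
$\|\nabla v\|^2=k^2\|v\|^2+\Re\la v,\Pi*\sigma\ra$, the bound
$\|\Pi*\sigma\|\prec1$, and (\ref{vpsi}).

We now evaluate the left sides. We have
$\la\cA_nv,\Pi*\sigma\ra=\sum_jq_j\la\cA_nv,\Pi_{x_j}\ra$. The term $j=0$ is
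$\prec1$ by (\ref{test}). By (\ref{add}) and the Mecke formula, the other
terms have the expectation
\begin{equation}\label{two}
 \varrho\int\bE\,\tau_y\psi(y)\,\la\cA_nv,\Pi_y\ra\,dy
 +\varrho\int\bE\,\tau_y|\psi(y)|^2\,\la\cA_n(\Pi*\psi_y),\Pi_y\ra\,dy .
\end{equation}

In the first integral, replace $\tau_y$ by $T$. We have
$\|\cA_nv\|\prec\lambda^{n+1/2}$. So the error is $O(\lambda^{n-c})$, by the
Schwarz inequality, (\ref{transport}) and Lemma \ref{L:local}. What remains
is $\varrho T\,\bE\la\cA_nv,v\ra$.

In the second integral, the inner product is a polynomial of degree $n$ in
$y$. Its coefficients have the form $\la\psi_y,\phi_y\ra$ with test functions
$\phi$. By the same three estimates, we may replace $\tau_y$ by $T$ and
$\psi_y$ by $Tg(\cdot-y)$ at a cost $O(\lambda^{n-c})$. The terms of degree
less than $n$ contribute $O(\lambda^{n-1+\ep})$. For $n=1$ the leading term is
a multiple of $y\cdot\la\nabla G_0\Pi,\Pi\ra$, which vanishes by parity. For
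$n=2$ the leading term gives $\varrho|T|^2\la G_0\Pi,\Pi\ra N_2$. Since
$1-\widehat\Pi(p)=(p^2-z)\widehat h_1(p)$, we have
$\widehat\Pi=1+O(\eta)$ on the sphere $|p|=k$. Therefore
\[
 \Im\la G_0\Pi,\Pi\ra\longrightarrow-\frac k{4\pi}
 \qquad\text{as }L\to\infty\text{ and then }\eta\to0 .
\]

We substitute these evaluations of (\ref{two}) into (\ref{id2}) and
(\ref{id1}). With (\ref{vpsi}) and (\ref{optical}), the result is
\begin{align*}
 2\cJ&=\varrho\Big(\Im T-\frac k{4\pi}|T|^2\Big)N_2+O(\lambda^{2-c})
 =\varrho\gamma|T|^2N_2+O(\lambda^{2-c}),\\
 k^2N_0&=\varrho\,(\Im T)\,\cJ+O(\lambda^{1-c}).
\end{align*}
Finally, (\ref{Qpalm}), (\ref{charges}) and (\ref{N0}) give
\begin{align*}
 L^{-3}\bE\cQ&\le2\varrho^2\gamma^2|T|^2N_2+O(\lambda^{1-c})
 =4\varrho\gamma\cJ+O(\lambda^{1-c})\\
 &=\frac{4\gamma k^2N_0}{\Im T}+O(\lambda^{1-c})
 =\frac{k^3}{\pi\varrho\Im T}+O(\lambda^{1-c}).
\end{align*}
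This proves Lemma \ref{L:main}, and with it the Main Theorem. \qed

\end{document}
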